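# Proportional Fairness Is Universal under Substitution: A Maximal Inequality for Flow Time in Polytope Scheduling

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Polytope Scheduling Problem (PSP), jobs arrive online and are processed at rates chosen from a packing polytope. Some classes of polytopes admit an $O(1)$-speed $O(1)$-competitive algorithm for weighted flow time, and others do not. Several sufficient conditions are known, most recently support submodularity and monotone prices, while the known lower bounds concern specially built polytopes. This leaves a basic question: *Which property of a polytope decides whether flow time is tractable?*

We answer it for every class that is closed under products and under substitution, that is, under letting jobs combine several coordinates through linear or CES utilities. Such a class is tractable if and only if its support functions satisfy a Hardy–Littlewood maximal inequality for harmonic means with a uniform constant $\kappa$. Proportional Fairness (PF) is $s/(s-\kappa)$-competitive at every speed $s>\kappa$. Conversely, every online algorithm with a bounded ratio needs speed $\Omega(\kappa^{1/4})$, even if it is clairvoyant and randomized. Hence PF is *universal*: if any algorithm has a bounded ratio on a closed class at speed $s$, then PF is $2$-competitive on it at speed $O(s^4)$.

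Without the closure assumption, the same inequality characterizes when all approximately proportionally fair schedules are competitive. It also gives constant speed for CES complements, and speed $O(\log\Delta)$ for intersections of $\Delta$ polymatroids.

## 1 Introduction

A scheduler that shares processors, memory or links must commit them before it knows what else will arrive. Usually it does not even know how long its present jobs will run. The Polytope Scheduling Problem of Im, Kulkarni, and Munagala [IKM18] describes such systems by a downward-closed polytope $\mathcal P$ of feasible processing rates. Job $j$ arrives at time $r_j$, has weight $w_j$, and completes at the time $C_j$ when it has received $p_j$ units of work. A *nonclairvoyant* algorithm does not know $p_j$ before then.

We study the weighted flow time $\sum_j w_j(C_j-r_j)$. As usual, the algorithm runs at a speed $s\ge1$ and is compared with an optimum of speed $1$ [KP00]. Call a class of polytopes *tractable* if there are constants $s$ and $C$ such that every member admits an $s$-speed $C$-competitive online algorithm. Two kinds of results are known.

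- **Sufficient conditions.** PF-monotone polytopes are tractable [IKM18], as are polytopes with a substitutes property [CIP25]. Jäger, Lindermayr, and Zondervan added support-submodular and sparse binary polytopes [JLZ26a], and then all classes with a suitable monotone pricing scheme [JLZ26b].
- **Hard instances.** On certain polytopes with $n$ jobs, deterministic nonclairvoyant algorithms need speed $\Omega(\sqrt{\log n})$ [IKM18]. On certain polytopes with $D$ constraints, all online algorithms need speed $\Omega(\sqrt{\log D})$ [JLZ26b].

One algorithm succeeds under each of these sufficient conditions. *Proportional Fairness* (PF) maximizes $\sum_j w_j\log y_j$ over the rates $y_j$ of the active jobs. Determining the tractable polytopes is an open problem [IKM18, CIP25, JLZ26a], and the repeated success of PF suggests a second one.

> *Which classes of polytopes are tractable? Does PF succeed whenever some online algorithm does?*

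### 1.1 Our Results

**The maximal constant.** Let $h(g)=\max_{x\in\mathcal P}\langle g,x\rangle$ be the support function of $\mathcal P\subseteq\mathbb R^D_{\ge0}$. A *price path* is a function $g\colon\mathbb R\to\mathbb R^D_{\ge0}$ with bounded support and finitely many steps.

**Definition 1.1 (Maximal constant).** The *harmonic maximal function* of a price path $g$ is
$$(Mg)_d(t)=\sup_{u>t}\Big(\frac1{u-t}\int_t^u\frac{\mathrm d\tau}{g_d(\tau)}\Big)^{-1},$$
where $1/0=\infty$ and $1/\infty=0$. The *maximal constant* $\kappa(\mathcal P)$ is the least $\kappa$ such that every price path satisfies
$$\int h(Mg(t))\,\mathrm dt\le\kappa\int h(g(t))\,\mathrm dt .$$

We treat the coordinates of $\mathcal P$ as job types, and jobs of one type share that coordinate's rate. A schedule is *$c$-fair* if it satisfies the optimality condition of PF up to a factor $c$ (Section 3.2). PF itself is $1$-fair.

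**Theorem 1.2.** For every $s>c\,\kappa(\mathcal P)$, every $c$-fair schedule of speed $s$ on $\mathcal P$ has weighted flow time at most $\frac{s}{s-c\kappa(\mathcal P)}\cdot\mathrm{OPT}$.

**A characterization.** Our main result is a converse. It concerns two ways of building larger systems. A *product* operates two systems side by side. A *substitution* treats the coordinates as services and introduces job types that turn an allocation $x$ of services into the rate
$$\sum_d a_dx_d\qquad\text{or}\qquad\Big(\sum_d\sqrt{a_dx_d}\Big)^2 .$$
These are utilities with constant elasticity of substitution (CES), as in resource scheduling with substitutes [IKM18].

Let $\overline{\mathcal C}$ be the closure of a class $\mathcal C$ under both operations, and call $\mathcal C$ *closed* if $\mathcal C=\overline{\mathcal C}$. Substitution can produce curved convex sets. Approximating them by polytopes changes speeds and maximal constants only by a factor $1+\varepsilon$.

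**Theorem 1.3 (Characterization).** For every class $\mathcal C$ and every $c>1$, the following are equivalent.

1. $\sup_{\mathcal P\in\mathcal C}\kappa(\mathcal P)<\infty$.
2. At some constant speed, all $c$-fair schedules on $\mathcal C$ are $O(1)$-competitive.
3. PF is $O(1)$-speed $O(1)$-competitive on $\overline{\mathcal C}$.
4. Some clairvoyant randomized online algorithm is $O(1)$-speed $O(1)$-competitive on $\overline{\mathcal C}$ for unit weights.

**Theorem 1.4 (Universality).** Suppose that a clairvoyant randomized online algorithm is $s$-speed $C$-competitive for unit weights on a closed class, for some finite $C$. Then PF is $2$-competitive for arbitrary weights on this class at speed $O(s^4)$. The hidden constant is absolute, and in particular independent of $C$.

On closed classes, therefore, clairvoyance, randomization, memory and unit weights together save at most a polynomial in the speed.

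**Bounding the constant.** Call $\mathcal P$ *lattice submodular* if $h(a)+h(b)\ge h(a\vee b)+h(a\wedge b)$ for all $a,b\ge0$. Boxes, polymatroids and generalized flow polytopes are examples [JLZ26a, Section 4.2], and so are their products.

**Theorem 1.5.** Every support-submodular polytope has $\kappa=O(1)$. If $\mathcal P$ is lattice submodular, then $\kappa(\mathcal P)\le2$, and the following hold.

- **(a)** Let $\rho\le\frac12$ and $\rho\ne0$. If jobs draw on $\mathcal P$ through CES utilities with exponents at least $\rho$, then $\kappa\le(1-\rho)^{1-1/\rho}$.
- **(b)** If each job has any finite number of execution modes, each using at most $\Delta\ge2$ coordinates of $\mathcal P$ in fixed proportions, then $\kappa\le e^2(1+\ln\Delta)$.

We compare these bounds with earlier ones.

- **Polymatroids.** We recover exactly the ratio $s/(s-2)$ of [JLZ26a]. The threshold $2$ is tight for PF on a single machine [Edm00].
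- **Complements.** The CES guarantees of [IKM18, JLZ26b] concern substitutes. Part (a) also covers complements ($\rho<0$), independently of the number of resources.
- **Intersections.** Part (b) gives speed $O(\log\Delta)$ for intersections of $\Delta$ polymatroids, where combining pricing schemes [JLZ26b] gives $O(\Delta)$. It also covers multipath routing with at most $\Delta$ hops. For jobs that use $\Delta$ ordinary packing constraints, speed $O(\log\Delta)$ is due to [JLZ26b].

### 1.2 Further Related Work

**Prices and duality.** Our upper bound is a dual-fitting argument in the style of [AGK12]. Dual solutions that aggregate future PF prices appear in the completion-time analyses of [IKM18, JLZ26a]. The closest work is [JLZ26b], which constructs prices that never rise while a job is active. We let prices move freely and charge their movement to $\kappa$. That paper also obtains speed $1+\varepsilon$ on support-submodular polytopes with a different algorithm. Its converse concerns the existence of its pricing schemes, whereas ours concerns all algorithms.

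**Maximal inequalities.** For arithmetic means, lattice-valued maximal inequalities define the Hardy–Littlewood property of Banach lattices [Bou84, GMT93]. The scalar harmonic maximal function corresponds to the minimal operator of [CN95]. We borrow standard tools from this area: the rising sun lemma, random dyadic grids, and stopping-time decompositions as in [HL19]. The constants in Proposition 4.4 are those of the classical Hardy inequalities for power means.

**Online techniques.** Our lower bound hides one job in a group, as in online matching [KVV90]. It nests this construction over time scales, as in set cover with delay [ACKT20]. Proposition 4.6 combines a replacement rule from streaming submodular maximization [CK15] with a hybrid argument like that of [WZ16].

### 1.3 Paper Organization

Section 2 outlines the proofs, and Section 3 fixes notation. Section 4 studies the maximal constant and proves Theorem 1.5. Section 5 proves Theorem 1.2, and Section 6 proves Theorems 1.3 and 1.4.

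## 2 Technical Overview

### 2.1 Why Harmonic Means Appear

Under PF, a job with price $\pi(t)$ runs at rate $w_j/\pi(t)$. Its remaining waiting cost per unit of work is therefore the harmonic mean of its future prices, divided by the speed. This is at most $M\pi(t)/s$. Hence the optimum gains on PF at rate at most $h(M\pi(t))/s$, while PF incurs cost at rate $h(\pi(t))$. The maximal constant compares the two integrals.

### 2.2 From a Large Constant to a Hard Instance

For the converse, we know nothing about $\mathcal P$ except that some price path has a large maximal function. We proceed in three steps.

**Separating time scales.** We replace the path by a martingale (Lemma 4.2). Its levels can then be spread over time scales that are arbitrarily far apart. This makes the speed bound independent of the competitive ratio.

**Removing lucky moments.** The martingale provides services that the optimum can produce cheaply at one moment and that are expensive on average afterwards. An online algorithm might still wait for another cheap moment. We therefore run all relabelings of the martingale in parallel copies of $\mathcal P$ and combine them by a CES utility. The resulting price is a harmonic mean over the copies, so it is high at every relevant later moment (Lemma 6.1).

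**Hiding the right job.** We offer each cheap moment to a group of $m$ jobs. All but a random one of them receive a second opportunity shortly afterwards. The optimum serves the exceptional job first, whereas an online algorithm devotes to it only a $1/m$ share of its effort in expectation.

## 3 Preliminaries

### 3.1 Polytope Scheduling

A *rate region* is a compact, convex, downward-closed set $\mathcal P\subseteq\mathbb R^D_{\ge0}$ with nonempty interior. A class is any set of rate regions. The support function $h=h_{\mathcal P}$ is monotone, convex and positively homogeneous. Operations on vectors, including means and maxima, act coordinatewise. We write $\mathbf e_d$ for a unit vector, and $a\mathbf 1_U$ for the vector $a$ with its entries outside $U$ set to zero.

An instance on $\mathcal P$ has finitely many jobs, each with a type $d_j\in[D]$ and with $p_j,w_j>0$. Rates $y\ge0$ are feasible if $\sum_jy_j\mathbf e_{d_j}\in\mathcal P$. With one job per type, this is the usual formulation of PSP. At speed $s$, job $j$ receives work at rate $sy_j$. Only the active jobs $A(t)=\{j:r_j\le t<C_j\}$ receive positive rates.

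### 3.2 Proportional Fairness

Given positive rates $y$ for the active set $A$, define the *prices*
$$\pi_d=\max\{w_j/y_j: j\in A,\ d_j=d\},$$
with $\max\emptyset=0$. Then $h(\pi)$ is the maximum of $\sum_{j\in A}w_j\hat y_j/y_j$ over all feasible $\hat y$. A schedule with finitely many rate changes is *$c$-fair* if at all times the active jobs have positive rates and
$$h(\pi(t))\le c\cdot w(A(t)).\tag{1}$$
For $c=1$, this is the first-order optimality condition of PF.

### 3.3 Utilities and Unit Costs

A *utility* is a nonzero, continuous, monotone, concave and positively homogeneous function on $\mathbb R^D_{\ge0}$. Utilities $u_1,\dots,u_n$ define the rate region
$$\mathcal P[u]=\Big\{y\in\mathbb R^n_{\ge0}: y_i\le u_i(x^i)\text{ for some }x^1,\dots,x^n\ge0\text{ with }\sum_ix^i\in\mathcal P\Big\}.$$
The *unit cost* of $u_i$ at prices $\pi$ is $\varphi_i(\pi)=\inf\{\langle\pi,x\rangle:u_i(x)\ge1\}$. We use the duality
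$$h_{\mathcal P[u]}(\alpha)=\min\{h(\pi):\pi\ge0,\ \varphi_i(\pi)\ge\alpha_i\text{ for all }i\}.\tag{2}$$

Here "$\le$" follows from $\alpha_iu_i(x)\le\langle\pi,x\rangle$. For the other direction, let $\alpha\ne0$, $v=h_{\mathcal P[u]}(\alpha)$, and $F(x)=\max\{\sum_i\alpha_iu_i(x^i):\sum_ix^i=x\}$. The convex set $\{F>v\}$ is disjoint from $\mathcal P-\mathbb R^D_{\ge0}$. Separation gives $\pi\ge0$ with $h(\pi)=v$ and $\langle\pi,x\rangle\ge v$ whenever $F(x)>v$. By homogeneity, $\langle\pi,x\rangle\ge F(x)\ge\alpha_iu_i(x)$ for all $x\ge0$.

The CES utility with exponent $\rho\le1$, $\rho\ne0$, is $(\sum_d(a_dx_d)^\rho)^{1/\rho}$, where the sum is over the coordinates with $a_d>0$. For $\rho=1$, its unit cost is $\min_d\pi_d/a_d$. Otherwise, Hölder's inequality gives
$$\varphi(\pi)=\Big(\sum_d(\pi_d/a_d)^{\rho^*}\Big)^{1/\rho^*},\qquad\rho^*=\frac{\rho}{\rho-1}.\tag{3}$$
Note that $\rho^*$ decreases with $\rho$. The closure $\overline{\mathcal C}$ uses only $\rho=1$ and $\rho=\frac12$. In the latter case, $1/\varphi(\pi)=\sum_da_d/\pi_d$.

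## 4 The Maximal Constant

For $q<1$ with $q\ne0$, define $M_q$ and $\kappa_q$ as in Definition 1.1, using the $q$-mean $(\frac1{u-t}\int_t^ug_d^q)^{1/q}$. Thus $\kappa=\kappa_{-1}\le\kappa_q$ for $q\ge-1$. If $\mathcal P\subseteq\mathcal P'\subseteq b\mathcal P$, then the constants of $\mathcal P$ and $\mathcal P'$ differ by a factor of at most $b$.

### 4.1 Products and Substitution

**Lemma 4.1.** We have $\kappa_q(\mathcal P\times\mathcal P')=\max\{\kappa_q(\mathcal P),\kappa_q(\mathcal P')\}$. If every $u_i$ is linear or CES with $\rho^*\le q$, then $\kappa_q(\mathcal P[u])\le\kappa_q(\mathcal P)$. In particular, $\kappa$ has the same supremum on $\mathcal C$ and on $\overline{\mathcal C}$.

*Proof.* The first claim holds because support functions add under products.

For the second, we observe that on every interval,
$$q\text{-mean of }\varphi_i(\pi)\ \le\ \varphi_i(q\text{-mean of }\pi).\tag{4}$$
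For linear utilities, a mean of minima is at most the minimum of the means. Otherwise, (3) expresses $\varphi_i^q$ as a weighted power mean of the variables $\pi_d^q$ with exponent $\rho^*/q$, up to a constant factor. This function is concave if $q>0$ and convex if $q<0$. In both cases, Jensen's inequality gives (4).

Given a price path $\alpha$ for $\mathcal P[u]$, choose a minimizer $\pi(t)$ in (2) on each step. By (4) and monotonicity, $(M_q\alpha)_i\le\varphi_i(M_q\pi)$. Hence
$$\int h_{\mathcal P[u]}(M_q\alpha)\le\int h(M_q\pi)\le\kappa_q(\mathcal P)\int h(\pi)=\kappa_q(\mathcal P)\int h_{\mathcal P[u]}(\alpha).\qquad\square$$

### 4.2 A Martingale Version

Let $\omega$ be uniform in $\{0,1\}^L$, and let $\mathbb E_k$ denote expectation given its first $k$ bits. For $g\colon\{0,1\}^L\to\mathbb R^D_{>0}$, set
$$G_k=\frac1{\mathbb E_k[1/g]},\qquad G^*=\max_{0\le k\le L}G_k,\qquad\mu(\mathcal P)=\sup_{L,g}\frac{\mathbb E\,h(G^*)}{\mathbb E\,h(g)}\ge1 .$$

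**Lemma 4.2.** $\kappa\le43\mu^2$.

*Proof.* Assume $\mu<\infty$. Fix an integer $K\ge1$ and a shift $z\in[0,2^K)$. Consider the grid intervals $z+2^k[i,i+1)$ with $|k|\le K$ and $i\in\mathbb Z$. For a price path $f$, let $f^*(t)$ be the maximum of its harmonic means over the grid intervals containing $t$. Then
$$\int h(f^*)\le\mu\int h(f).\tag{5}$$
Indeed, replacing $f$ by its harmonic mean on each shortest interval preserves $f^*$. It does not increase $\int h(f)$, as $h$ is monotone and convex. Now apply the definition of $\mu$ inside each longest interval, handling zero entries by continuity.

Let $g$ be a price path and $\eta=1/(4\mu)$. For a grid interval $Q$, let $Q^+$ be $Q$ without its initial $\eta$-fraction, and let $\lambda(Q)$ be the harmonic mean of $g$ over $Q^+$. Put $\Lambda_z(t)=\max_{Q\ni t}\lambda(Q)$ and $f=g+\eta\Lambda_z$. In each coordinate with $\lambda(Q)>0$,
$$\int_Q\frac1f\le\frac{\eta|Q|}{\eta\lambda(Q)}+\frac{|Q^+|}{\lambda(Q)}\le\frac{2|Q|}{\lambda(Q)} .$$
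Thus $\Lambda_z\le2f^*$. By (5), $\int h(\Lambda_z)\le2\mu\int h(g)+\frac12\int h(\Lambda_z)$, and so
$$\int h(\Lambda_z)\le4\mu\int h(g).\tag{6}$$

Choose $z$ uniformly at random. Suppose that $g_d$ has harmonic mean $H$ on $[t,t+T]$, where $2^{-K}\le T\le2^K$. Let $Q\ni t$ be the grid interval with $T/2<|Q|\le T$. With probability $\eta$, the point $t$ lies in $Q\setminus Q^+$. In this case, $Q^+\subseteq[t,t+T]$ and $|Q^+|\ge\frac38T$, so $\lambda(Q)_d\ge\frac38H$. Therefore $H\le\frac{32}3\mu\,\mathbb E_z\Lambda_z(t)_d$.

By convexity of $h$ and (6), the maximal inequality holds with constant $\frac{128}3\mu^2$ for these window lengths. Let $K\to\infty$ and apply monotone convergence. $\square$

### 4.3 Polymatroids, Complements, and Intersections

For a finite union $E$ of bounded intervals and $\theta\in(0,1)$, let
$$E^\theta=\{t:|E\cap[t,u]|>\theta(u-t)\text{ for some }u>t\}.$$
Apply Riesz's rising sun lemma to $t\mapsto|E\cap(-\infty,t]|-\theta t$. It shows that $E^\theta$ is a finite union of bounded open intervals that contains all but finitely many points of $E$. Moreover, each component $(a,b)$ satisfies
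$$|E\cap[t,b]|\ge\theta(b-t)\quad\text{for }t\in[a,b],\text{ with equality at }t=a.\tag{7}$$
Define the price path $T_\theta g$ by $(T_\theta g)_d(t)=\sup\{\lambda>0:t\in\{g_d\ge\lambda\}^\theta\}$, with $\sup\emptyset=0$.

**Lemma 4.3.** Let $a\ge1$, and suppose that $\int h(T_\theta g)\le B\theta^{-a}\int h(g)$ for all $g$ and $\theta$. Then $\kappa_q\le B(1-aq)^{-1/q}$ for every nonzero $q<1/a$.

*Proof.* Fix a window $[t,u]$ and a coordinate $d$. Let $\lambda(\theta)$ be the nonincreasing rearrangement of $g_d$ on this window, rescaled to $(0,1)$. Then $\lambda(\theta)\le(T_\theta g)_d(t)$ for almost all $\theta$. For the probability measure $\mathrm d\xi=(1-aq)\theta^{-aq}\,\mathrm d\theta$, the power mean inequality gives
$$\Big(\int_0^1\lambda^q\,\mathrm d\theta\Big)^{1/q}=(1-aq)^{-1/q}\Big(\int(\theta^a\lambda)^q\,\mathrm d\xi\Big)^{1/q}\le(1-aq)^{-1/q}\int\theta^a\lambda\,\mathrm d\xi .$$
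Hence $M_qg\le(1-aq)^{-1/q}\int\theta^aT_\theta g\,\mathrm d\xi$. Apply $h$, use convexity, and integrate over time. $\square$

**Proposition 4.4.** If $\mathcal P$ is lattice submodular, then $\kappa_q\le(1-q)^{-1/q}$.

*Proof.* We verify the hypothesis of Lemma 4.3 with $a=B=1$. Consider the finitely many pairs $(d,\lambda)$ in which $\lambda$ is a positive value of $g_d$. On sets of such pairs, $f(S)=h(\bigvee_{(d,\lambda)\in S}\lambda\mathbf e_d)$ is monotone and submodular.

Label each component $I$ of $\{g_d\ge\lambda\}^\theta$ by $(d,\lambda)$, and put $E_I=I\cap\{g_d\ge\lambda\}$. Order all labeled components by their left endpoints. For $t\in I$, let $m_I(t)\ge0$ be the marginal value of the label of $I$ with respect to the labels of the earlier components containing $t$. Telescoping and submodularity give
$$h(T_\theta g(t))=\sum_{I\ni t}m_I(t),\qquad h(g(t))\ge\sum_{I:\,t\in E_I}m_I(t).$$

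As $t$ increases within $I$, earlier components can end but cannot begin. Thus $m_I$ is nondecreasing, so it is a nonnegative combination of indicators of final segments of $I$. By (7), $\int_{E_I}m_I\ge\theta\int_Im_I$. Summing over $I$ yields $\int h(g)\ge\theta\int h(T_\theta g)$. $\square$

*Proof of Theorem 1.5 for lattice-submodular $\mathcal P$.* Taking $q=-1$ gives $\kappa\le2$. For (a), take $q=\rho^*\ge-1$ and apply Lemma 4.1, noting that $(1-q)^{-1/q}=(1-\rho)^{1-1/\rho}$.

For (b), a mode has the utility $\min_da_dx_d$, taken over at most $\Delta$ coordinates. For $\rho<0$, this is within a factor $\Delta^{1/|\rho|}$ of the CES utility with the same coefficients. Take $\rho=-\ln\Delta$. By (a), the region of mode rates has
$$\kappa\le e\,(1+\ln\Delta)^{1+1/\ln\Delta}\le e^2(1+\ln\Delta).$$
Adding up the mode rates of each job is a linear substitution, which does not increase $\kappa$. $\square$

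The next result shows that enlarging the closure would not change Theorem 1.3.

**Proposition 4.5.** For every $K\ge1$ there are $q>0$ and $K'$ such that $\kappa\le K$ implies $\kappa_q\le K'$. Consequently, $\kappa$ stays bounded under arbitrarily nested products and CES substitutions with $\rho\in(0,1]$. It also stays bounded under intersections of a bounded number of regions.

*Proof.* Let $\eta=1/(4K)$ and $\theta_0=1-\eta$. Suppose $(T_{\theta_0}g)_d(t)=\lambda>0$, and let $b$ be the right end of the component of $\{g_d\ge\lambda\}^{\theta_0}$ containing $t$. On $[t,b)$, coordinate $d$ of $g+\eta T_{\theta_0}g$ is at least $\eta\lambda$. By (7), it is at least $\lambda$ outside an $\eta$-fraction. Hence $T_{\theta_0}g\le2M(g+\eta T_{\theta_0}g)$. As in (6), this gives $\int h(T_{\theta_0}g)\le4K\int h(g)$.

Next, $E^{\theta\theta'}\subseteq(E^\theta)^{\theta'}$. This is clear for points of $E^\theta$. Let $t\in E^{\theta\theta'}\setminus E^\theta$ have the witness $u$. If $u\in E^\theta$, move it to the right end of its component. It remains a witness by (7). Now $[t,u]$ meets only whole components, so (7) gives $|E^\theta\cap[t,u]|=|E\cap[t,u]|/\theta>\theta'(u-t)$.

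It follows that $T_{\theta_0^n}g\le T_{\theta_0}^ng$ for all $n\ge1$. Thus Lemma 4.3 applies with $B=4K$ and $\theta_0^{-a}=4K$. Take $q=1/(2a)$.

The claim on substitutions follows from Lemma 4.1. An intersection of $\Delta$ regions arises from their product through the utilities $\min_ix_{i,d}$. These are within a factor $\Delta^{1/q-1}$ of CES utilities with $\rho^*=q$. $\square$

### 4.4 Support-Submodular Polytopes

A region is *support submodular* [JLZ26a] if $U\mapsto h(a\mathbf 1_U)$ is submodular for every $a\ge0$. The following bound and Lemma 4.2 complete the proof of Theorem 1.5.

**Proposition 4.6.** If $\mathcal P$ is support submodular, then $\mu\le96$.

*Proof.* Let $\partial(d,\lambda\mid a)$ be the increase of $h$ when coordinate $d$ rises from $0$ to $\lambda$ and the other coordinates equal those of $a$. By support submodularity, setting entries of $a$ to zero cannot decrease it. Let $R$ be a uniformly random subset of $[D]$, with complement $\bar R$.

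We maintain a vector $a$ and credits $b_d$, all initially zero. Process the *offers* $(k,d)$ in lexicographic order. The *gain* of an offer is
$$\delta=\tfrac12\,\mathbb E_R\,\partial(d,G_{k,d}\mid a\mathbf 1_R).$$
If $\delta>2b_d$, accept the offer by setting $a_d=G_{k,d}$ and $b_d=\delta$. Let $S$ be the total gain of the accepted offers. Credits more than double upon acceptance, so at the end $S/2\le\sum_db_d\le S$.

*We first show $h(G^*)\le6S$ for every $\omega$.* Maintain a second vector $o$, initially zero. Set $o_d=G^*_d$ just before processing the first offer with $G_{k,d}=G^*_d$. Consider $\Gamma=\mathbb E_R\,h(a\mathbf 1_R+o\mathbf 1_{\bar R})$.

An update of $a_d$ matters only if $d\in R$, and an update of $o_d$ only if $d\notin R$. By monotonicity and support submodularity, either update raises $\Gamma$ by at most the gain of the current offer. Updates of $a$ thus contribute at most $S$. Every offer for $d$ has gain at most twice the final credit $b_d$, so updates of $o$ contribute at most $2S$. At the end, convexity gives $\frac12h(G^*)\le\mathbb E_R\,h(G^*\mathbf 1_{\bar R})\le\Gamma\le3S$.

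*We next show $\mathbb ES\le16\,\mathbb Eh(g)$.* Call the offer $(k,d)$ *bad* if $g_d<G_{k,d}/4$. Given the first $k$ bits, this has probability at most $\frac14$, by Markov's inequality for $1/g_d$. These bits determine the gain and whether the offer is accepted. Hence the bad accepted offers have expected total gain at most $\mathbb ES/4$.

Let $U$ be the set of coordinates whose last accepted offer is not bad. Then $\mathbb E\sum_{d\in U}b_d\ge\mathbb ES/4$, and the final vector satisfies $a\mathbf 1_U\le4g$. Insert the coordinates of $U$ in the order of their last acceptance. When $d$ was last accepted, its predecessors in this order already had their final values. Support submodularity therefore gives
$$4h(g)\ge\mathbb E_R\,h(a\mathbf 1_{U\cap R})\ge\sum_{d\in U}b_d .$$
Taking expectations finishes the proof. $\square$

### 4.5 A Class with Unbounded Constant

Consider $n$ pages with $k\ge2$ types each, where transmitting a page serves all of its types at once. Then $h(g)=\max_i\sum_lg_{i,l}$. Let $g_{i,l}$ equal $1/k$ on $[i,i+k^{l-1})$, equal $1$ on $[i+k^{l-1},i+k^l)$, and vanish elsewhere. We have $h(g)\le2$, so $\int h(g)\le2(n+k^k)$.

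For $t\in[i,i+1)$, the window $[t,i+k^l]$ shows that $(Mg)_{i,l}(t)\ge\frac14$. Hence $\int h(Mg)\ge nk/4$, and $\kappa\ge k/16$ when $n\ge k^k$. These are the polytopes of broadcast scheduling, for which a scalable algorithm is known [BKN14]. By Theorem 1.3, no constant guarantee extends to their closure.

## 5 Weighted Flow Time under a Maximal Inequality

*Proof of Theorem 1.2.* Let $y$ be the $c$-fair schedule, $\mathrm{ALG}$ its cost, and $\pi$ its price path. For $t\in[r_j,C_j)$,
$$p_j\ge s\int_t^{C_j}y_j\ge s\,w_j\int_t^{C_j}\frac1{\pi_{d_j}}\ge\frac{s\,w_j(C_j-t)}{(M\pi)_{d_j}(t)} .$$
Rearranging gives
$$w_j(C_j-r_j)\le w_j(t-r_j)+\frac{p_j}s(M\pi)_{d_j}(t),$$
which holds trivially for $t\ge C_j$ as well.

Let $y^*$ be any schedule of speed $1$, with completion times $C^*_j$. Average the last inequality with the probability density $y^*_j(t)/p_j$, and sum over all jobs. Since $y^*(t)$ is feasible,
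$$\mathrm{ALG}\le\sum_jw_j(C^*_j-r_j)+\frac1s\int h(M\pi).$$
By Definition 1.1 and (1), $\int h(M\pi)\le c\kappa\int w(A(t))\,\mathrm dt=c\kappa\cdot\mathrm{ALG}$. Solving for $\mathrm{ALG}$ proves the theorem. $\square$

## 6 Tractability Implies a Maximal Inequality

Fix $g\colon\{0,1\}^L\to\mathbb R^D_{>0}$, and let $V=\mathbb Eh(G^*)$. Choose $x(\omega)\in\mathcal P$ with $\langle x,G^*\rangle=h(G^*)$. Write $x=\sum_{k=0}^Lx^k$ by assigning each coordinate $d$ to the first $k$ with $G_{k,d}=G^*_d$. Then
$$v_k=\mathbb E\langle x^k,G_k\rangle\qquad\text{satisfies}\qquad\sum_kv_k=V.$$
Let $\mathcal K=\{k:v_k>0\}$.

### 6.1 Prices on a Tree

For leaves $\sigma,\sigma'$ of a rooted tree, let $\operatorname{dep}(\sigma,\sigma')$ be the depth of their lowest common ancestor.

**Lemma 6.1.** Suppose $\mathbb Eh(g)=1$, and take a finite rooted tree whose leaves all have depth $L+1$. There is a region $\mathcal R\in\overline{\{\mathcal P\}}$ with one coordinate $(\sigma,k)$ for each leaf $\sigma$ and each $k\in\mathcal K$, such that the following hold for every leaf $\sigma$.

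1. $\sum_{k\in\mathcal K}\mathbf e_{(\sigma,k)}\in\mathcal R$.
2. There is $\beta^\sigma\ge0$ with $h_{\mathcal R}(\beta^\sigma)\le1$ and $\beta^\sigma_{(\sigma',k)}=v_k$ whenever $\operatorname{dep}(\sigma,\sigma')=k$.
3. There is $\gamma^\sigma\ge0$ with $h_{\mathcal R}(\gamma^\sigma)\le V$ and $\gamma^\sigma_{(\sigma',k)}\ge v_k$ whenever $\operatorname{dep}(\sigma,\sigma')\ge k$.

*Proof.* Take one copy of $\mathcal P$ for each labeling $\ell$ of the nodes at depths $1,\dots,L$ by bits. Let $n$ be the number of copies, and let $\ell(\sigma)\in\{0,1\}^L$ list the labels on the path to $\sigma$. We obtain $\mathcal R$ from the product of the copies by giving coordinate $(\sigma,k)$ the utility
$$u_{(\sigma,k)}(z)=\Big(\sum_{\ell,d}\sqrt{a_{\ell d}\,z_{\ell d}}\Big)^2,\qquad a_{\ell d}=\frac{x^k_d(\ell(\sigma))\,G_{k,d}(\ell(\sigma))^2}{(nv_k)^2}.$$

For the first claim, allocate $x^k(\ell(\sigma))$ in copy $\ell$ to $(\sigma,k)$. The total allocation in this copy is at most $x(\ell(\sigma))\in\mathcal P$. Since $\ell(\sigma)$ is uniform for a uniform $\ell$, the utility is $(\mathbb E\langle x^k,G_k\rangle/v_k)^2=1$.

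For the second claim, give copy $\ell$ the prices $g(\ell(\sigma))/n$, and let $\beta^\sigma$ be the vector of unit costs. By (2), $h_{\mathcal R}(\beta^\sigma)\le\mathbb Eh(g)=1$. With $\omega=\ell(\sigma)$ and $\omega'=\ell(\sigma')$, formula (3) reads
$$\frac1{\beta^\sigma_{(\sigma',k)}}=\frac1{v_k^2}\,\mathbb E_\ell\sum_d\frac{x^k_d(\omega')\,G_{k,d}(\omega')^2}{g_d(\omega)}.\tag{8}$$
If $\operatorname{dep}(\sigma,\sigma')=k$, then $\omega$ shares its first $k$ bits with $\omega'$, and its other bits are uniform and independent of $\omega'$. Thus $\mathbb E[1/g_d(\omega)\mid\omega']=1/G_{k,d}(\omega')$, and (8) equals $1/v_k$.

For the third claim, use the prices $G^*(\ell(\sigma))/n$ instead. Their total value is $V$. If $\operatorname{dep}(\sigma,\sigma')\ge k$, then $G^*(\omega)\ge G_k(\omega)=G_k(\omega')$. Hence the analogue of (8) is at most $1/v_k$. $\square$

### 6.2 A Lower Bound for All Online Algorithms

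**Theorem 6.2.** Let $s\ge1$ and $C<\infty$. Suppose that every region in $\overline{\{\mathcal P\}}$ admits a clairvoyant randomized online algorithm that is $s$-speed $C$-competitive for unit weights. Then $\mu(\mathcal P)\le20s^2$.

*Proof.* Normalize $\mathbb Eh(g)=1$. We must show that $V\le20s^2$. Let $m=\lceil4s\rceil$, and let $N$ be a large square. Take the tree of depth $L+1$ in which every internal node has children $(i,b)$ for $i\in[N]$ and $b\in[m]$. Let $\mathcal R$ be the region from Lemma 6.1.

**The job types.** For each node $z$ of depth $k\in\mathcal K$, each $i\in[N-1]$ and each $a\in[m]$, create a type $(z,i,a)$ with a linear utility on $\mathcal R$. Its nonzero coefficients are as follows.

- *Early options:* coefficient $1$ on $(\sigma,k)$ if $\sigma$ is in the subtree of a child $(i,b)$ of $z$, for any $b$.
- *Late options:* coefficient $m$ on $(\sigma,k)$ if $\sigma$ is in the subtree of a child $(i+1,b)$ of $z$ with $b\ne a$.

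These types define a fixed region $\mathcal R'\in\overline{\{\mathcal P\}}$, which the algorithm may know in advance.

**The arrivals.** The root is *visited* during $[0,1)$. A visit to a node $z$ of depth $k\le L$ consists of $N$ consecutive steps of length $\tau_k=N^{-k-1}$. At the start of step $i$, draw $b_i\in[m]$ uniformly and independently, and visit the child $(i,b_i)$ during this step. Thus exactly one leaf $\sigma(t)$ is visited at each time $t\in[0,1)$.

If $k\in\mathcal K$ and $i<N$, release a *group* of $m$ jobs at the start of step $i$, one of each type $(z,i,a)$. Each has weight $1$ and size $\tau_k/2$. We call the job with $a=b_{i+1}$ *stranded*. There are $N^k(N-1)$ groups at depth $k$, and their release dates are deterministic.

**The optimum.** At time $t$, produce one unit of $(\sigma(t),k)$ for every $k\in\mathcal K$. This is feasible by Lemma 6.1(1). Suppose that $t$ lies in step $i$ of the visit at depth $k$. Use the unit as follows, skipping groups that do not exist.

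- Give $1/2$ to the stranded job of step $i$, for which it is an early option.
- Give $1/(2m)$ to each nonstranded job of step $i-1$, for which it is a late option.

Every job then runs at rate $1/2$ for a whole step and completes. At most $2m$ jobs per depth are active at any time, and all jobs finish by time $1$. Therefore
$$\mathrm{OPT}\le2m(L+1),\qquad\text{and hence}\qquad\mathbb E[\mathrm{ALG}]\le2m(L+1)C.\tag{9}$$

**Billing the algorithm.** At time $t\in[0,1)$, price the coordinates of $\mathcal R$ by $\beta^{\sigma(t)}+\gamma^{\sigma(t)}/m^2$. Bill each unit of work done by the algorithm at the unit cost of its job type. By (2) and Lemma 6.1, the total bill is at most
$$s\,(1+V/m^2).\tag{10}$$

Consider a group released in step $i$ of a visit to a node $z$ of depth $k$. We bound the unit costs of its jobs during this visit.

- During step $i$, each early option has price at least $v_k/m^2$, by Lemma 6.1(3). Each late option belongs to a child of $z$ other than the current one, so its price is at least $v_k$, by Lemma 6.1(2). All $m$ jobs thus have unit cost at least $v_k/m^2$.
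- During every later step, no option of the stranded job belongs to the current child of $z$. All its options have price at least $v_k$, so its unit cost is at least $v_k/m$.

Let $W_a$ be the work done on job $a$ during step $i$. Let $W'$ be the work done on the stranded job in the rest of the visit. The bill for the group is at least
$$\frac{v_k}m\Big(\frac1m\sum_aW_a+W'\Big).$$
The draw $b_{i+1}$ is independent of the algorithm's random bits and of all arrivals before step $i+1$. Hence $\mathbb E[W_{b_{i+1}}]=\mathbb E[\frac1m\sum_aW_a]$.

Call a stranded job *overdue* if it is unfinished when the visit ends. If it is not overdue, then $W_{b_{i+1}}+W'=\tau_k/2$. The expected bill for the group is therefore at least
$$\frac{v_k\tau_k}{2m}\cdot\Pr[\text{its stranded job is not overdue}].\tag{11}$$

**Few jobs are overdue.** Let $n_k$ be the expected number of overdue jobs at depth $k$. At most $N^k\sqrt N$ groups at this depth are released in the last $\sqrt N$ steps of their visit. Every other overdue job has flow time at least $\sqrt N\tau_k$. By (9),
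$$\tau_kn_k\le\frac{1+2m(L+1)C}{\sqrt N}.$$

Summing (11) over all groups and comparing with (10), we obtain
$$\sum_{k\in\mathcal K}\frac{v_k}{2m}\Big(1-\frac1N-\tau_kn_k\Big)\le s\Big(1+\frac V{m^2}\Big).$$
The numbers $m$, $L$, $C$ and $v_k$ do not depend on $N$. Letting $N\to\infty$ gives
$$\frac V{2m}\le s+\frac{sV}{m^2}\le s+\frac V{4m}.$$
Hence $V\le4ms\le20s^2$. $\square$

The construction releases at most one job of each type. It works unchanged for any polytope inside $\mathcal R'$ that contains the finitely many rate vectors used in (9). It is therefore a lower bound in the usual formulation of PSP.

### 6.3 Approximately Fair Schedules

We now work on $\mathcal P$ itself, without products or substitutions. Let $\nu$ be the supremum of $\mathbb Eh(G^*)$ over all $L$ and all $g$ with $h(g(\omega))\le1$ for every $\omega$.

**Lemma 6.3.** $\mu\le86\nu$.

*Proof.* Given $g$, let $Z_k=\mathbb E_k\sqrt{h(g)}$ and $\psi=1/h(g)$. The Cauchy–Schwarz inequality gives $G_k\le\mathbb E_k[\psi^2g]/(\mathbb E_k\psi)^2$. By convexity of $h$ and the power mean inequality,
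$$h(G_k)\le1/\mathbb E_k\psi\le Z_k^2 .$$

View $G$ and $Z$ as functions on the nodes of the binary tree. Declare the root *principal*. For each principal node $Q$, also declare principal its *successors*, which are the highest descendants $Q'$ with $Z(Q')>2Z(Q)$. Since $Z$ at most doubles in one step, $Z(Q')\le4Z(Q)$.

On the leaves below $Q$, define $g^Q$ to be $G(Q')$ in the subtree of each successor $Q'$, and $g$ elsewhere. Then $h(g^Q)\le16Z(Q)^2$. Moreover, $g^Q$ and $g$ have the same harmonic mean at every node whose lowest principal ancestor, counting the node itself, is $Q$. By subadditivity of $h$,
$$\mathbb Eh(G^*)\le16\nu\sum_{Q\text{ principal}}\Pr[Q]\,Z(Q)^2 .$$
Along each path, the principal values of $Z$ more than double. The sum is thus at most $\frac43\mathbb E\max_kZ_k^2$. By Doob's $L^2$ inequality, $\mathbb E\max_kZ_k^2\le4\,\mathbb EZ_L^2=4\,\mathbb Eh(g)$. Hence $\mu\le\frac{256}3\nu$. $\square$

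**Theorem 6.4.** Let $c>1$ and $s\ge1$. If every $c$-fair schedule of speed $s$ on $\mathcal P$ has cost at most $C\cdot\mathrm{OPT}$, then $\mu(\mathcal P)\le344\,Cs^2/(c-1)$.

*Proof.* Let $h(g)\le1$ everywhere, and define $x^k$ and $V$ as above. By Lemma 6.3, it suffices to show that $V\le4Cs^2/(c-1)$. Regard $g$, $G_k$ and $x^k$ as functions on $[0,1)$ via binary expansion. Divide $[0,1)$ into slots of length $\varepsilon=2^{-L'}$, where $L'\ge L$.

**The instance.** We first prescribe when each job is active and determine the sizes afterwards. For each slot $[t,t+\varepsilon)$ and each pair $(k,d)$ with $x^k_d(t)>0$, release a job $j$ of type $d$ at time $t$. Let $Q_j\ni t$ be the dyadic interval of length $2^{-k}$. The job stays active until $Q_j$ ends, and its weight is
$$w_j=\varepsilon\,x^k_d(t)\,G_{k,d}(t)/|Q_j|.$$
These jobs satisfy $\sum_jw_j|Q_j|=V$. Add one *background* job of type $1$ and weight $s/(c-1)$, active throughout $[0,1)$.

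Let $y^{\mathrm{pf}}(t)$ be the PF rates for the prescribed active set. Define $y(t)\le y^{\mathrm{pf}}(t)$ by
$$\frac{w_j}{y_j(t)}=\frac{w_j}{y_j^{\mathrm{pf}}(t)}+s\,g_{d_j}(t).$$
Let $p_j$ be the work that $j$ receives at speed $s$ while active. Then $y$ is a schedule with exactly the prescribed active sets. It is $c$-fair, because $h(\pi(t))\le w(A(t))+s\le c\cdot w(A(t))$.

**The cost of the schedule.** Flipping all bits of $\omega$ reverses time and preserves the dyadic intervals. The flow times of a nonbackground job in the two orientations sum to at least $|Q_j|$. Hence one orientation has $\mathrm{ALG}\ge V/2$, and we use that one.

**The optimum.** A nonbackground job released at time $t$ for the pair $(k,d)$ has size
$$p_j\le w_j\int_{Q_j}\frac1{g_d}=\varepsilon\,x^k_d(t).$$
Since $\sum_kx^k(t)\in\mathcal P$, a schedule of speed $1$ can finish all these jobs in their release slots. Their total cost is at most $\varepsilon2^LV$. The background job can then run alone and finish by time $1+s$. Thus
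$$\frac V2\le C\Big(\varepsilon2^LV+\frac{2s^2}{c-1}\Big).$$
Letting $\varepsilon\to0$ proves the claim. $\square$

### 6.4 Completing the Proofs

*Proof of Theorem 1.3.* Statement 1 implies statement 2 by Theorem 1.2. Together with Lemma 4.1, it also implies statement 3, and statement 3 implies statement 4. Statement 4 bounds $\mu$ on $\mathcal C$ by Theorem 6.2, and statement 2 does so by Theorem 6.4. In either case, Lemma 4.2 yields statement 1. $\square$

*Proof of Theorem 1.4.* By Theorem 6.2 and Lemma 4.2, every region in the class has $\kappa\le43(20s^2)^2$. At twice this speed, Theorem 1.2 shows that PF is $2$-competitive. $\square$

## 7 Conclusion

On classes closed under products and substitution, one inequality for the support function decides whether weighted flow time is tractable. PF succeeds whenever any online algorithm does.

**The optimal speed.** On the closure of $\mathcal P$, the speed needed for a bounded competitive ratio lies between $\Omega(\kappa^{1/4})$ and $\kappa+\varepsilon$. We do not know whether the exponent $4$ in Theorem 1.4 is necessary. We also do not determine which classes admit speed $1+\varepsilon$.

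**Classes that are not closed.** For such classes, the maximal inequality is sufficient for tractability, and it is necessary for all approximately fair schedules to succeed. We do not claim that it is necessary for algorithms tailored to the class. Broadcast scheduling (Section 4.5) indicates that such algorithms can exploit structure that the closure destroys.
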